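\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Br}{Br}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\title{Finiteness of the Moufang loop of $R$-equivalence classes\\ on a cubic surface with a double-six}
\author{Claude}
\date{Autonomous unpublished manuscript}

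\begin{document}
\maketitle

\begin{center}
\large\textbf{Abstract}
\end{center}
Let $V$ be a smooth cubic surface over a number field $k$ with a Galois-stable double-six. This holds, for example, whenever $\Br(V)/\Br(k)$ has even order. We prove that finitely many rational parametrizations give all the points of $V(k)$. In particular, the commutative Moufang loop $V(k)/R$ is finite. This solves Manin's finiteness problem for a family that contains minimal surfaces and has all four geometric moduli. The proof combines a second descent, carried out on a cubic threefold with six nodes, with a local-global principle for quadratic norms in a half-dimensional subspace of a number field.

\section{Introduction}
\label{intro}
In this paper $V\subset\PP^3$ is a smooth cubic surface over a field $k$ of characteristic zero. Drawing chords does not make $V(k)$ a group. Manin \cite{manin} found that it does make certain quotients of $V(k)$ into commutative Moufang loops. The basic such quotient comes from the following relation.
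\begin{defi}
$R$-equivalence is the equivalence relation on $V(k)$ generated by the pairs $(f(0),f(\infty))$, where $f:\PP^1_k\to V$ is a $k$-morphism.
\end{defi}
Manin's theory raises two questions about such loops: whether they are associative, and whether they are finite when $k$ is a number field. Kanevsky \cite{kanevsky} found a non-associative loop of congruence classes over $\Q_3(\sqrt{-3})$. Here we take up the second question for $V(k)/R$. It is the analogue for surfaces of the weak Mordell--Weil theorem. It also has a plain Diophantine meaning: if all solutions of a cubic equation are given by finitely many formulas in free parameters, then $V(k)/R$ is finite.

Finiteness is known when $V$ is not minimal over $k$ (Section \ref{prior}). We know of no published result that gives it for a minimal cubic surface with a rational point over a number field. Our main result, Theorem \ref{main}, proves finiteness, together with the existence of finitely many parametrizations, for every $V$ with a Galois-stable double-six. By Swinnerton-Dyer \cite{sd} (see also \cite{ej2}), this family contains every cubic surface for which $\Br(V)/\Br(k)$ has even order. Every smooth cubic surface over $\overline{\Q}$ has a model in the family over some number field, and minimal members over $\Q$ are constructed in \cite{ej1}.

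The usual way to prove such a theorem is to show that the universal torsors are stably rational. We take a different route, which resembles descent by a $2$-isogeny and its dual. The surface is the determinant of a Hermitian $3\times3$ matrix over a quadratic field $K$. The discriminant $\delta$ of a singular Hermitian matrix, taken modulo norms from $K$, has finitely many values on $V(k)$. Points with $\delta=1$ lift to a cubic threefold $W$ with six nodes, which has a discriminant of its own. We show that the points of $W$ with a given discriminant are parametrized by a rational variety. Because of the nodes, there may be infinitely many discriminants on $W(k)$. We connect them by rational families of chords of a quartic curve through the nodes. To produce enough chords we need rational points on intersections of $m$ quadrics in $4m$ variables, and we find these with Hooley's $\Delta$-function (Theorem \ref{norms}).

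The result is unconditional. It does not cover surfaces without a stable double-six, and it does not determine $V(k)/R$ exactly in all cases. Section \ref{conjecture} describes what is left.

\section{Composition of points, double-sixes}
\label{summary}
Let $X$ be a geometrically integral cubic hypersurface. We call a pair of points $x,y\in X$ \emph{transversal} if they span a line that meets $X$ in three distinct points. These points are then smooth, and the third is denoted by $x\circ y$. The transversal pairs form an open subset of $X\times X$ on which $\circ$ is a morphism, and $x\circ(x\circ y)=y$. A general line through a smooth point $x$ meets $X$ in three distinct points. Hence $y\mapsto x\circ y$ is a birational involution of $X$.

\begin{theorem}[{\cite[Theorems 13.1 and 14.3]{manin}}]
\label{maninthm}
Suppose that $V(k)\neq\emptyset$. Every $R$-equivalence class is Zariski dense in $V$. The operation $\circ$ induces on $V(k)/R$ the structure of a symmetric quasigroup, and the law $XY=U\circ(X\circ Y)$, for a fixed class $U$, makes it a commutative Moufang loop.
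\end{theorem}

A \emph{double-six} on $V_{\bar k}$ consists of two sets $e_1,\dots,e_6$ and $g_1,\dots,g_6$ of pairwise skew lines such that $e_i$ meets $g_j$ exactly when $i\ne j$. It is \emph{stable} if the Galois group preserves the set of twelve lines. The other fifteen lines $f_{ij}$ are labelled so that $f_{ij}$ meets $e_i,e_j,g_i,g_j$ and no other line of the double-six. Two of them meet exactly when their pairs of indices are disjoint. Each half of the double-six is contracted by a birational morphism to $\PP^2$. The pull-backs $D,D'$ of the class of a line satisfy $D+D'=-2K_V$.

The surface $V$ is \emph{minimal} if it has no non-empty Galois-stable set of pairwise skew lines.

\section{Some prior results}
\label{prior}
\subsection{Finiteness of $R$-equivalence}
\label{nonminimal}
Over local fields, $R$-equivalence is finite on every smooth projective rationally connected variety \cite{kollar}. Some $2$-adic cubic surfaces are studied in detail in \cite{ksh}.

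Over a number field, Colliot-Th\'el\`ene and Sansuc proved the following \cite[Proposition 2.8.13]{cts}. If all universal torsors with a rational point over a geometrically rational surface are stably rational, then its rational points are covered by the rational points of finitely many smooth $k$-rational varieties. The hypothesis is a birational invariant \cite[\S2.9]{cts}. It holds for conic bundles with four singular fibres \cite{ctsk}, and Tschinkel and Zhang recently proved it for quartic del Pezzo surfaces \cite[Theorem 1.1]{tz}. A non-minimal cubic surface with a rational point is $k$-birational to $\PP^2$ or to a quartic del Pezzo surface. So Theorem \ref{main} is known for such surfaces.

The hypothesis fails for general geometrically rational surfaces, and such a surface over $\Q(s,t)$ can have infinitely many $R$-equivalence classes \cite{stz}.

\subsection{Determinantal cubics}
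Taking orthogonal complements of spaces of $3\times3$ matrices turns determinantal cubic surfaces into cubic threefolds with six nodes. This geometry goes back to C.~Segre and was developed by Hassett and Tschinkel \cite{ht}. The fibration of the threefold by rational quartics through the nodes is described in \cite{dolgachev}. We use a Hermitian form of this construction and prove the facts we need. The Brauer class of a stable double-six is studied in \cite{sd,ej2}.

\subsection{Hooley's function}
Let $A$ be a number field and $\chi$ a non-trivial quadratic ray class character of $A$. For an integral ideal $\fa$ put
\[
\Delta(\fa;\chi)=\sup_{u\in\mathbb R,\ 0\le v\le1}\Big|\sum_{\fd\mid\fa,\ e^u<\N\fd\le e^{u+v}}\chi(\fd)\Big|,
\]
and define $\Delta(\fa)$ in the same way with $1$ in place of $\chi$. Let $\tau$ count ideal divisors. For coprime $\fa,\fb$ the triangle inequality gives $\Delta(\fa\fb;\chi)\le\tau(\fb)\Delta(\fa;\chi)$, and likewise for $\Delta(\cdot)$. We use the following extension of results of Hooley \cite{hooley} and of de la Bret\`eche and Tenenbaum \cite{bt1}.
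\begin{theorem}[{Sofos \cite{sofos}; see \cite[\S2.5]{bs}}]
\label{sofos}
Fix an integer $q\geq1$ and $\varepsilon>0$. As $\fa$ runs over the squarefree products of prime ideals of degree one with $\N\fa\le Y$ and $\gcd(\N\fa,q)=1$,
\[
\sum\frac{\Delta(\fa)}{\N\fa}\ll(\log Y)^{1+\varepsilon},\qquad
\sum\frac{\Delta(\fa;\chi)^2}{\N\fa}\ll(\log Y)^{1+\varepsilon}.
\]
\end{theorem}
Section \ref{analytic} follows the strategy used for binary quartic forms by Daniel \cite{daniel}, by de la Bret\`eche and Tenenbaum \cite{bt2}, and by Browning and Sofos \cite{bs}. Their setting corresponds to $m=2$ in Theorem \ref{norms}. We need $m=3[k:\Q]$.

\section{Definitions and main result}
\label{defs}
Let $V$ have a rational point and a stable double-six whose two halves are conjugate. Let $K=k(\sqrt d)$ be the field of definition of each half. For a field $F\supset k$ and $a,b\in F^*$, we write $a\equiv b$ if $a/b$ is a norm from $K\otimes_kF$.

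Let $\HH$ be the $9$-dimensional $k$-space of Hermitian $3\times3$ matrices over $K$, with the non-degenerate pairing $\tr(xy)$. A star denotes the conjugate transpose, and $\adj$ denotes the adjugate. We identify $\HH\otimes\bar k$ with the space of all $3\times 3$ matrices over $\bar k$.

If $x\in\HH\otimes F$ has rank $2$, then $\adj x$ has rank $1$. The matrices $aa^*$ with $a\in K^3$ span $\HH$, so we can choose $a$ such that
\begin{equation}
\label{delta}
\delta(x):=-a^*(\adj x)\,a
\end{equation}
is non-zero. Then $\adj x=-\delta(x)ww^*$ for some vector $w$. Modulo norms, $\delta(x)$ does not depend on $a$, and it is unchanged by scaling $x$ and by changing the basis of $K^3$. For $x=\diag(b,c,0)$ it equals $-bc$. Thus $\delta(x)\equiv1$ exactly when the non-degenerate part of $x$ is a hyperbolic plane.

By Lemma \ref{rep} below, there is a $4$-dimensional subspace $L\subset\HH$ such that $V=\{\det=0\}\subset\PP(L)$. Put
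\[
W=\{\det=0\}\subset\PP(L^\perp)\cong\PP^4 .
\]
Let $Z\subset W$ be the reduced locus of matrices of rank $1$, and let $W_2=W\setminus Z$.

All points of $V$ have rank $2$, because $V$ is smooth and the differential of $\det$ at $M$ is the pairing with $\adj M$. Hence the quaternion algebras $(d,\delta/\lambda^2)$, for varying $a$ in \eqref{delta} and linear forms $\lambda$, define one class in $\Br(V)$. In particular $\delta$ is constant, modulo norms, on $R$-equivalence classes of $V(k)$.

\begin{theorem}
\label{main}
Let $V$ be a smooth cubic surface with a stable double-six over a number field $k$. There are finitely many smooth $k$-rational varieties $Y_i$ and $k$-morphisms $\varphi_i:Y_i\to V$ such that
\[
V(k)=\bigcup_i\varphi_i(Y_i(k)).
\]
In particular, $V(k)/R$ is finite.
\end{theorem}

For minimal surfaces the two halves are necessarily conjugate, and we prove a more precise statement.

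\begin{theorem}
\label{precise}
Suppose in addition that $V$ is minimal and $V(k)\ne\emptyset$. Let $S$ be the set of places $v$ such that $Z(k_v)=\emptyset$ and $\delta(x)\not\equiv1$ for some $x\in W_2(k_v)$. Then:\\
(i) $S$ is finite, and $\delta$ takes finitely many values modulo norms on $V(k)$.\\
(ii) At most $2^{\#S}$ classes of $V(k)/R$ have a given value of $\delta$. If $S$ is empty, $R$-equivalence therefore coincides with Brauer equivalence.\\
(iii) The $Y_i$ in Theorem \ref{main} can be taken to be open subsets of $\mathbb A^{11}_k$.
\end{theorem}

The arithmetic input is the following theorem, in which $(\ ,\ )_w$ is the Hilbert symbol.

\begin{theorem}
\label{norms}
Let $A$ be a number field of degree $2m$ and let $d\in A^*$ be a non-square. Let $\Sigma\subset A$ be a $\Q$-subspace of dimension $m$ that contains $1$ and lies in no proper subfield. Let $\mathcal T$ be a finite set of places of $\Q$ containing $\infty$ and the primes ramified in $A(\sqrt d)$. Suppose that $\sigma_0\in\Sigma\setminus\{0\}$ satisfies $\prod_{w\mid\mathcal T}(d,\sigma_0)_w=1$. Then the non-zero $\sigma\in\Sigma$ with
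\[
(d,\sigma)_w=(d,\sigma_0)_w\ \text{ for }w\mid\mathcal T,\qquad (d,\sigma)_w=1\ \text{ for all other places $w$ of }A
\]
are Zariski dense in $\Sigma$.
\end{theorem}

\section{Descent to a cubic threefold with six nodes}
\label{geometry}
In this section $k$ is any field of characteristic zero, and $V$ and $K$ are as at the beginning of Section \ref{defs}.

\begin{lemma}
\label{rep}
There is a $4$-dimensional subspace $L\subset\HH$ with $V=\{\det=0\}\subset\PP(L)$. Over $\bar k$, the maps that send a point of $V$ to its left and right kernels are the contractions of the two halves of the double-six.
\end{lemma}

\begin{lemma}
\label{nodes}
(i) $Z$ consists of six geometric points. If $V$ is minimal, they are conjugate.\\
(ii) $W$ is a geometrically integral cubic threefold, and $W_2$ is smooth.\\
(iii) For $x\in W_2$ the space $\{M\in L:xMx=0\}$ is non-zero and consists of singular matrices. On the open set $W^\circ\subset W_2$ where it has dimension $1$, it defines a morphism $\pi:W^\circ\to V$.
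\end{lemma}

\begin{lemma}
\label{chord}
Let $F\supset k$ be a field. Suppose that an $F$-line in $\PP(\HH)$ meets $\{\det=0\}$ in three distinct geometric points, which form an $F$-point $y$ and a point $x$ over a quadratic \'etale $F$-algebra $E$. Then $\delta(y)\equiv\N_{E/F}\delta(x)$. In particular, for transversal pairs of $F$-points on $V$ or on $W$,
\begin{equation}
\label{mult}
\delta(x_1\circ x_2)\equiv\delta(x_1)\delta(x_2).
\end{equation}
\end{lemma}

\begin{proposition}
\label{rational}
Let $c=1$, or let $c=\delta(y)$ for some $y\in W_2(k)$. There are dense open subsets $U_c\subset\mathbb A^4_k$ and $\Omega_c\subset W_2$ and a dominant morphism $\psi_c:U_c\to\Omega_c$ such that
\[
\psi_c(U_c(k))=\{x\in\Omega_c(k):\delta(x)\equiv c\}.
\]
\end{proposition}

\begin{proposition}
\label{quartic}
Let $\bm P\in V(k)$ lie on none of the $27$ lines, and let $\delta(\bm P)\equiv1$.\\
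(i) There is $x\in W^\circ(k)$ with $\pi(x)=\bm P$.\\
(ii) Suppose that $Z=\operatorname{Spec}A$ for a field $A$. Then there are a generator $\theta$ of $A/k$, a dense open subset $\Sigma^\circ$ of the affine $3$-space $\Sigma=k+k\theta+k\theta^2$, and a morphism $y:\Sigma^\circ\to W_2$ such that
\[
\delta(y(\sigma))\equiv\N_{A/k}(\sigma)\qquad\text{for all }\sigma\in\Sigma^\circ(k).
\]
\end{proposition}

We use the following notation. For a plane $\Pi\subset K^3$, let $\HH_\Pi\subset\HH$ be the $4$-dimensional space of matrices whose columns lie in $\Pi$. A Hermitian form vanishes on $\Pi$ exactly when it is orthogonal to $\HH_\Pi$, and it is then singular. The planes $\Pi$ are parametrized by the rational fourfold $R_{K/k}\PP^2$. Over $\bar k$, a point of this fourfold is a pair of planes, one for the columns and one for the rows.

\subsection{Proof of Lemma \ref{rep}}
Since $V(k)\neq\emptyset$, the class $D$ comes from a line bundle on $V_K$. By \cite[\S6]{beauville}, this bundle is the cokernel of a matrix of linear forms $M_0:\mathcal O_{\PP^3}(-1)^3\to\mathcal O_{\PP^3}^3$ over $K$. Moreover $\det M_0$ defines $V$, and the transpose of $M_0$ has cokernel of class $D'$.

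Conjugation exchanges $D$ and $D'$, so $M_0^*$ and $M_0$ have isomorphic cokernels. By uniqueness of minimal resolutions, $M_0^*=gM_0h$ with $g,h\in GL_3(K)$. Then $M_0=(h^*g)M_0(hg^*)$. The only automorphisms of a line bundle on $V_K$ are scalars, so $h^*g=\lambda$ and $hg^*=\lambda^{-1}$ for some $\lambda\in K^*$. It follows that $\lambda\bar\lambda=1$ and $(M_0h)^*=\lambda M_0h$. Write $\lambda=\mu/\bar\mu$ by Hilbert's Theorem 90. The matrix $\mu M_0h$ is Hermitian. Its four coefficient matrices are independent because $V$ is not a cone, and we let $L$ be their span. The two kernel maps are given by $|D|$ and $|D'|$. Q.E.D.

\subsection{Proof of Lemma \ref{nodes}}
(i) We work over $\bar k$. The matrix $z=v\,{}^tv'$ lies in $L^\perp$ exactly when ${}^tv'Mv=0$ for all $M\in L$. For a given $v\neq 0$, such a $v'\neq0$ exists exactly when the map $M\mapsto Mv$ from $L$ to $\bar k^3$ has a kernel of dimension at least $2$. This means that $v$ is the image of one of the six lines contracted by the right kernel map. The kernel then has dimension exactly $2$, so $v'$ is unique up to a scalar. Thus $Z$ has six points.

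Each $z\in Z$ gives two lines, $\{Mv=0\}$ and $\{{}^tv'M=0\}$, one in each half of the double-six. At a common point $M$ of these lines, $\adj M$ would be proportional to $z\in L^\perp$, and $V$ would be singular. So the lines form a pair $\{e_i,g_i\}$, and the Galois group permutes these pairs as it permutes $Z$.

If the action is not transitive, there is an orbit of size $1$, $2$ or $3$. After renumbering, one of the sets $\{e_1,g_1\}$, $\{f_{12}\}$, $\{f_{12},f_{13},f_{23}\}$ is then Galois-stable. Hence $V$ is not minimal.

(ii) If $x\in W_2$ were a critical point of $\det|_{L^\perp}$, then $\adj x$ would be a matrix of rank $1$ in $L$. There is no such matrix. So $W$ is a hypersurface in $\PP^4$ with finitely many singular points, and it is geometrically integral.

(iii) Let $\Pi$ be the column space of $x$. The equation $xMx=0$ says that $M$ is orthogonal to $\HH_\Pi$. Since $x\in\HH_\Pi\cap L^\perp$, this imposes at most three linear conditions on $L$. Q.E.D.

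\subsection{Proof of Lemma \ref{chord}}
The three points are smooth on $\{\det=0\}$, so they have rank $2$. Let a prime denote the non-trivial automorphism of $E/F$. Scale $x$ by a unit of $E$ so that $y=x+x'$. Then
\[
\det(s_1x+s_2x')=\mu\,s_1s_2(s_1-s_2),\qquad\mu\in E^*,\quad\mu'=-\mu .
\]
Over $\bar F$, a pencil with three distinct singular members can be diagonalized by left and right multiplication by matrices of determinant $1$. We then have $x=\diag(0,b,c)$, $x'=\diag(a,0,-c)$, $y=\diag(a,b,0)$ and $\mu=abc$. This shows that
\begin{equation}
\label{adjsum}
\det(\adj x+\adj x'+\adj y)=-\mu^2 .
\end{equation}
Write $\adj x=-\delta(x)ww^*$ and $\adj y=-\delta(y)w_0w_0^*$, and let $\gamma=\det(w,w',w_0)\in K\otimes E$. The left side of \eqref{adjsum} equals $-\delta(x)\delta(x)'\delta(y)\gamma\bar\gamma$. Therefore $\gamma$ is a unit, and
\[
\delta(y)\,\N_{E/F}\delta(x)=(\mu/\gamma)\overline{(\mu/\gamma)}.
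\]
Since $\gamma'=-\gamma$, the element $\mu/\gamma$ lies in $K\otimes F$. This proves the first assertion, and the case $E=F\times F$ gives \eqref{mult}. Q.E.D.

\subsection{Proof of Proposition \ref{rational}}
Fix a rational function $h$ on $W$ that represents $\delta$ as in \eqref{delta}, divided by the square of a linear form. Over the dense open subset of $W_2$ where both its numerator and denominator are non-zero, let $C_c$ be the conic bundle
\[
z_1^2-dz_2^2=c\,h(x).
\]
We show that $C_c$ is $k$-rational.

First let $c=1$. Let $I$ be the variety of pairs $(x,\Pi)$ such that $x\in W_2$ vanishes on $\Pi$. Such a plane contains the kernel of $x$ and corresponds to an isotropic line in the non-degenerate part of $x$. So $I\to W_2$ is a smooth conic bundle birational to $C_1$. In particular $I$ is an integral fourfold.

For a given $\Pi$, the matrices $x\in L^\perp$ that vanish on $\Pi$ form the space $(L+\HH_\Pi)^\perp$. If $L\cap\HH_\Pi\ne0$, then $\Pi$ consists of the column and row spaces of a point of $V$. This confines $\Pi$ to a surface. For general $\Pi$ there is therefore exactly one solution $x\in\PP(L^\perp)$. It is singular, and it lies outside the finite set $Z$, because a fixed non-zero form does not vanish on a general plane. Hence $I$ is birational to $R_{K/k}\PP^2$, and $C_1$ is rational.

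Now let $c=\delta(y)$. By \eqref{mult} over $F=k(W)$ we have $h(y\circ x)\equiv c\,h(x)$. So $C_c$ is birational to the pull-back of $C_1$ by the birational involution $x\mapsto y\circ x$, and it is rational too.

Let $U_c$ be a dense open subset of $C_c$ isomorphic to an open subset of $\mathbb A^4_k$. Let $\psi_c$ be the projection and $\Omega_c$ its image, which is open. The conic over $x\in\Omega_c(k)$ has a rational point exactly when $\delta(x)\equiv c$. Its rational points are then dense, so one of them lies in $U_c$. Q.E.D.

\subsection{Proof of Proposition \ref{quartic}}
\subsubsection{A quartic curve above $\bm P$}
Since $\delta(\bm P)\equiv1$, we may choose a basis of $K^3$ in which $\bm P$ is the matrix
\[
M_{\bm P}=\begin{pmatrix}0&\sqrt d&0\\-\sqrt d&0&0\\0&0&0\end{pmatrix}.
\]
For $t=(t_0,t_1)$ put $u={}^t(t_0,t_1,0)$ and $e={}^t(0,0,1)$. The form $M_{\bm P}$ vanishes on the plane $\Pi_t=\langle u,e\rangle$. The elements of $\HH_{\Pi_t}$ are
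\begin{equation}
\label{xt}
x=a\,u\,{}^tu+b_1(u\,{}^te+e\,{}^tu)+b_2\sqrt d\,(u\,{}^te-e\,{}^tu)+c\,e\,{}^te .
\end{equation}
They are all orthogonal to $M_{\bm P}$. So the condition $x\in L^\perp$ is a system of three linear equations in $a,b_1,b_2,c$, whose four columns have degrees $2,1,1,0$ in $t$.

The system has rank $3$ for every $t\in\PP^1(\bar k)$. Otherwise a pencil in $L$ containing $M_{\bm P}$ would vanish on $\Pi_t$, and it would be a line on $V$ through $\bm P$. Cramer's rule now gives binary forms $a,b_1,b_2,c$ of degrees $2,3,3,4$ with no common zero. They define a $k$-morphism $t\mapsto x(t)$ from $\PP^1$ to $W$. From \eqref{xt},
\begin{equation}
\label{adjxt}
\adj x(t)=-f(t)\,w\,{}^tw,\qquad f=b_1^2-db_2^2-ac,\qquad w={}^t(t_1,-t_0,0).
\end{equation}

\subsubsection{The roots of $f$}
Let $z=v\,{}^tv'\in Z(\bar k)$. Neither $v$ nor $v'$ is proportional to $e$, because $\bm P$ lies on no line. The equation ${}^tv'M_{\bm P}v=0$ says that the first two coordinates of $v$ and of $v'$ define the same point $t_z\in\PP^1$. This is the unique $t$ with $z\in\HH_{\Pi_t}$. Hence $x(t_z)=z$, $f(t_z)=0$ and $a(t_z)\neq0$. Conversely, $f(t)=0$ implies $x(t)\in Z$. So the zeros of the sextic $f$ are in Galois-equivariant bijection with $Z(\bar k)$. In particular $f$ and $a$ are non-zero forms.

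For $t\in\PP^1(k)$ with $f(t)\neq0$, the column space of $x(t)$ is $\Pi_t$. Since the system has rank $3$, we get $x(t)\in W^\circ$ and $\pi(x(t))=\bm P$. This proves (i).

\subsubsection{Chords of the quartic}
Under the hypothesis of (ii), $f$ is irreducible. Use the affine coordinate $t=t_0/t_1$. Then $f(t)=f_6\N_{A/k}(t-\theta)$ with $f_6\in k^*$ and $A=k(\theta)$. By \eqref{xt} and \eqref{adjxt} we have $\tr(\adj x(t)\cdot x(t'))=-f(t)a(t')(t-t')^2$. Therefore
\[
\det\big(s\,x(t)+s'x(t')\big)=-(t-t')^2\,ss'\,\big(s\,f(t)a(t')+s'f(t')a(t)\big).
\]
So the pair $x(t),x(t')$ is transversal whenever $t\ne t'$ and neither is a root of $af$.

Write $\sigma\in\Sigma$ as $g(\theta)$ with $g(t)=g_2t^2+g_1t+g_0$. Let $\Sigma^\circ$ be the open set where $g_2\neq0$ and $g$ is separable and prime to $af$. Put $y(\sigma)=x(t)\circ x(t')$, where $t,t'$ are the roots of $g$. This is symmetric in $t,t'$, so it defines a $k$-morphism. By Lemma \ref{chord} and \eqref{adjxt},
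\[
\delta(y(\sigma))\equiv f(t)f(t')=f_6^2\,g_2^{-6}\,\N_{A/k}(g(\theta))\equiv\N_{A/k}(\sigma).
\]
Q.E.D.

\section{Proof of the local-global principle for norms}
\label{analytic}
In this section we prove Theorem \ref{norms} and use its notation. The symbol $\N$ denotes the absolute norm, and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $\varepsilon$ and on the data of the theorem.

Let $\Lambda=\Sigma\cap\mathcal O_A$, and fix a Euclidean norm on $\Sigma\otimes\mathbb R$. Multiplying by the square of an integer, we may assume that $\sigma_0\in\Lambda$. Choose an integer $q$ whose prime factors are the primes in $\mathcal T$, such that $\sigma/\sigma_0$ is the square of a unit at every $w\mid q$ whenever $\sigma\in\sigma_0+q\Lambda$. Choose a closed ball $\mathcal B$ with centre $\sigma_0$ on which the norm form does not vanish. For large $B$ put
\[
\mathcal A=(\sigma_0+q\Lambda)\cap B\mathcal B,\qquad X=B^m .
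\]
\emph{From now on all ideals are integral and prime to $q$.} For non-zero $\sigma\in\Lambda$, let $\fn(\sigma)$ be the part of $(\sigma)$ that is prime to $q$. Let $\chi$ be the character of $A(\sqrt d)/A$.

Every $\sigma\in\mathcal A$ has the required symbols at $w\mid\mathcal T$, and $\N\fn(\sigma)\asymp X^2$. Hilbert reciprocity gives
\begin{equation}
\label{recip}
\chi(\fn(\sigma))=1\qquad(\sigma\in\mathcal A).
\end{equation}
The sum $r(\sigma)=\sum_{\fd\mid\fn(\sigma)}\chi(\fd)$ is non-negative. It is positive exactly when each inert prime divides $\fn(\sigma)$ to an even power, that is, when $(d,\sigma)_w=1$ for all $w\nmid\mathcal T$. We have $r(\sigma)\ll B^\varepsilon$, and a fixed hypersurface contains $O(B^{m-1})$ points of $\mathcal A$. So Theorem \ref{norms} follows from the next statement.

\begin{proposition}
\label{asymptotic}
There is a constant $C>0$ such that $\sum_{\sigma\in\mathcal A}r(\sigma)=(C+o(1))X$.
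\end{proposition}

Put $\Lambda_\fd=\Lambda\cap\fd$ and $\rho(\fd)=[\Lambda:\Lambda_\fd]^{-1}\ge1/\N\fd$. The function $\rho$ is multiplicative on ideals with coprime norms. Let $\lambda(\fd)$ be the length of a shortest non-zero vector of $\Lambda_\fd$. By Minkowski's theorem, $\lambda(\fd)\ll(\N\fd)^{1/m}$. The set $(\sigma_0+q\Lambda)\cap\fd$ is a coset of $q\Lambda_\fd$, so the standard count of lattice points in a ball gives
\begin{equation}
\label{count}
\#(\mathcal A\cap\fd)=\kappa X\rho(\fd)+O\big(1+(B/\lambda(\fd))^{m-1}\big)
\end{equation}
uniformly in $\fd$, with a constant $\kappa>0$.

Call an ideal \emph{simple} if its norm is squarefree, and \emph{full} if its norm is squarefull. Every ideal is uniquely the product of a simple and a full ideal with coprime norms. We need three lemmas.

\begin{lemma}
\label{density}
Let $\eta=1/(8m)$.\\
(i) $\rho(\fd)=1/\N\fd$ for simple $\fd$.\\
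(ii) For almost all $p$ we have $\rho(\fd)\le p^{-2}$ whenever $\N\fd=p^i$ with $i\ge2$. Moreover, $\sum_{\fd\text{ full}}\rho(\fd)(\N\fd)^\eta<\infty$.\\
(iii) The series $\sum\chi(\fd)\rho(\fd)$, ordered by norm, converges to a number $\mathfrak S>0$.
\end{lemma}

\begin{lemma}
\label{mean}
Let $F\ge0$ be a function on ideals with $F((1))=1$ and $F(\fa\fb)\le F(\fa)\tau(\fb)^2$ for coprime $\fa,\fb$. Suppose that for some $\gamma\geq1$ and every $\varepsilon>0$,
\[
\sum_{\fa\text{ simple},\ \N\fa\le H}\frac{F(\fa)}{\N\fa}\ll(\log H)^{\gamma+\varepsilon}.
\]
Then for $H\ge3$,
\[
\sum_{\sigma\in\Lambda,\ 0<|\sigma|\le H}F(\fn(\sigma))\ll H^m(\log H)^{\gamma-1+\varepsilon}.
\]
\end{lemma}
By Theorem \ref{sofos}, this applies with $\gamma=1$ to $F=\Delta(\cdot)$ and to $F=\Delta(\cdot\,;\chi)^2$.

\begin{lemma}
\label{short}
Uniformly in $j\geq 0$ and $1\le U\le X$,
\[
\sum_{e^{j-1}<\N\fd\le e^j,\ \lambda(\fd)\le U}\lambda(\fd)^{1-m}\ll U(\log X)^\varepsilon .
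\]
\end{lemma}

\subsection{Proof of Lemma \ref{density}}
Since $1\in\Lambda$, the index $1/\rho(\fd)$ is at least the least positive integer in $\fd$. This gives (i).

The lattice $\Lambda$ contains a primitive element of $A$, because $A$ has only finitely many subfields. For almost all $p$, this element generates the ring $\mathcal O_A/p$. For such $p$, if the image of $\Lambda$ in $\mathcal O_A/\fd$ has order $p$, then $\mathcal O_A/\fd=\mathbb F_p$. This proves the first part of (ii).

A prime $p\nmid q$ is unramified in $A$. So there are at most $(j+1)^{2m}$ ideals whose least positive integer is $p^j$, and each has norm at most $p^{2mj}$. For almost all $p$, the Euler factor of the series in (ii) is therefore
\[
1+O\Big(\sum_{j\ge1}(j+1)^{2m}p^{j/4-\max(j,2)}\Big)=1+O(p^{-3/2}).
\]
The remaining factors converge by the same bound with $j$ in place of $\max(j,2)$.

Let $L_q(s,\chi)$ be the $L$-function without its factors above $q$. By (i) and (ii),
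\[
\sum\chi(\fd)\rho(\fd)(\N\fd)^{-s}=L_q(1+s,\chi)\,G(s),
\]
where $G$ is an Euler product whose Dirichlet series converges absolutely at $s=0$. The series for $L_q(1,\chi)$ converges to a positive number. So the series in (iii) converges to $L_q(1,\chi)G(0)$. The factor of $G(0)$ at $p$ is a positive multiple of
\[
\sum_{\fd\mid p^\infty}\chi(\fd)\rho(\fd)=\int_{\Lambda\otimes\mathbb Z_p}\ \sum_{\fd\mid p^\infty,\ \fd\mid\sigma}\chi(\fd)\,d\sigma .
\]
The integrand is non-negative, and it equals $1$ near $\sigma=1$. Hence $G(0)>0$. Q.E.D.

\subsection{Proof of Lemma \ref{mean}}
We use a simple form of the method of Erd\H os and Shiu \cite{shiu}. We may assume that $H$ is large. Put
\[
\ell=\log\log H,\qquad u=\ell/\sqrt{\log\ell},\qquad y=H^{1/u}.
\]
Write $\fn(\sigma)=\fa\fb$, where $\fa$ collects the prime factors above rational primes $p\le y$. The ideal $\fb$ has $O(u)$ prime factors with multiplicity, so $\tau(\fb)^2\ll(\log H)^\varepsilon$.

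\subsubsection{Case 1: $\N\fa\le H^{1/8}$}
Let $\nu(n)$ be the proportion of $\sigma\in\Lambda/n\Lambda$ with $n\mid\N\sigma$. For $p\nmid q$ we have $\nu(p)<1$, since $1\in\Lambda$. By Lemma \ref{density} and inclusion-exclusion, $\nu(p)=n_p/p+O(p^{-2})$, where $n_p\le 2m$ is the number of primes of degree one above $p$.

Fix $\fa$. For squarefree $n\le H^{1/8}$ prime to $q\N\fa$, splitting into classes modulo $n\N\fa$ gives
\[
\#\{\sigma\in\Lambda_\fa:|\sigma|\le H,\ n\mid\N\sigma\}=\kappa'H^m\rho(\fa)\nu(n)+O(H^{m-1}n\N\fa)
\]
with a constant $\kappa'$. The errors add up to $O(H^{m-5/8})$, while $H^m\rho(\fa)\ge H^{m-1/8}$. Apply the fundamental lemma of the sieve \cite[Lemma 6.3]{ik} and Mertens' theorem for $A$. The number of $\sigma$ that give this $\fa$ is
\[
\ll H^m\rho(\fa)\prod_{p\le y,\ p\nmid q\N\fa}(1-\nu(p))\ll H^m\rho(\fa)\frac{\ell^{2m}}{\log y}\ll H^m\rho(\fa)(\log H)^{-1+\varepsilon}.
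\]
Factoring $\fa$ into a simple and a full ideal, and using Lemma \ref{density}, we get $\sum_{\N\fa\le H}F(\fa)\rho(\fa)\ll(\log H)^{\gamma+\varepsilon}$. So this case satisfies the required bound.

\subsubsection{Case 2: $\N\fa>H^{1/8}$}
If $\N\fc\le H$, then $\Lambda_\fc$ has $O(H^m\rho(\fc))$ points of length at most $H$, because it contains $(\N\fc)\Lambda$. In the present case $\fa$ has a divisor $\fc$ with $H^{1/8}<\N\fc\le H^{1/8}y^{2m}\le H$. Put $s=\log u/\log y$, which is at most $\eta$ for large $H$. By Lemma \ref{density}, the number of $\sigma$ in this case is
\[
\ll H^m\sum_{\fc}\rho(\fc)\Big(\frac{\N\fc}{H^{1/8}}\Big)^s\ll H^{m-s/8}\exp\Big(2m\sum_{p\le y}p^{s-1}\Big),
\]
where $\fc$ runs over the ideals supported above primes $p\le y$. By convexity $p^s\le1+u\log p/\log y$, so the last sum over $p$ is $O(\ell)$. Also $H^{-s/8}=\exp(-\frac18u\log u)$, and $u\log u/\ell\to\infty$. So the number of these $\sigma$ is $O(H^m(\log H)^{-J})$ for every fixed $J$.

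Since $F\le\tau^2$, Cauchy's inequality finishes the proof once we know that
\[
\sum_{0<|\sigma|\le H}\tau(\fn(\sigma))^4\ll H^m(\log H)^{O(1)}.
\]
For this we use van der Corput's device. The ideal $\fn(\sigma)$ is a product of $O(1)$ ideals, each of which is prime or has norm at most $H$. So it has a divisor $\fc$ with $\N\fc\le H$ and $\tau(\fn(\sigma))\ll\tau(\fc)^{O(1)}$. The sum is therefore $\ll H^m\sum_{\N\fc\le H}\rho(\fc)\tau(\fc)^{O(1)}$, and Lemma \ref{density} gives the bound. Q.E.D.

\subsection{Proof of Lemma \ref{short}}
Choose a shortest non-zero vector $v$ in each $\Lambda_\fd$. Then $\fd\mid\fn(v)$, so a given $v$ is chosen for at most $\Delta(\fn(v))$ ideals in the stated range of norms. The sum is therefore at most
\[
\sum_{v\in\Lambda,\ 0<|v|\le U}\Delta(\fn(v))\,|v|^{1-m}.
\]
Split this into dyadic ranges of $|v|$ and apply Lemma \ref{mean}. Q.E.D.

\subsection{Proof of Proposition \ref{asymptotic}}
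Put $T=(\log X)^{1/100}$. By \eqref{recip}, the involution $\fd\mapsto\fn(\sigma)\fd^{-1}$ preserves $\chi$. For large $B$ this gives
\[
r(\sigma)=2\sum_{\substack{\fd\mid\fn(\sigma)\\ \N\fd\le X/T}}\chi(\fd)+E(\sigma),\qquad
E(\sigma)=\sum_{\substack{\fd\fd'=\fn(\sigma)\\ \N\fd,\ \N\fd'>X/T}}\chi(\fd).
\]

\subsubsection{Small divisors}
Sum the first term over $\mathcal A$ using \eqref{count}. Bound the errors by Lemma \ref{short}, with $U\ll e^{j/m}$ in the $j$-th range of norms. The result is
\[
2\kappa X\sum_{\N\fd\le X/T}\chi(\fd)\rho(\fd)+O\Big(\frac XT+B^{m-1}\Big(\frac XT\Big)^{1/m}(\log X)^\varepsilon\Big)=(2\kappa\mathfrak S+o(1))X .
\]
It remains to show that $\sum_{\sigma\in\mathcal A}|E(\sigma)|=o(X)$.

\subsubsection{Middle divisors}
The ideals $\fd,\fd'$ in $E(\sigma)$ have norms in an interval $\mathcal I=(X/T,\,C_1XT)$, with $C_1$ constant. Hence $|E(\sigma)|\ll\Delta(\fn(\sigma);\chi)\log T$, and Lemma \ref{mean} gives
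\[
\sum_{\sigma\in\mathcal A}E(\sigma)^2\ll X(\log X)^\varepsilon .
\]
By Cauchy's inequality it is enough to prove that
\begin{equation}
\label{support}
\#\{\sigma\in\mathcal A:E(\sigma)\neq0\}\ll X(\log X)^{-1/(200m)} .
\end{equation}

Let $\omega$ count distinct prime factors, and let $\omega^*(\fn)=\sum_\fp\min(2,v_\fp(\fn))$. Apply Lemma \ref{mean} to $F=(3/2)^{\omega^*}$, with $\gamma=3/2$. The number of $\sigma\in\mathcal A$ with $\omega^*(\fn(\sigma))>\frac32\log\log X$ is
\[
\ll X(\log X)^{\frac12-\frac32\log\frac32+\varepsilon}\ll X(\log X)^{-1/10}.
\]
We have $\omega(\fd)+\omega(\fd')\le\omega^*(\fd\fd')$. So every other $\sigma$ with $E(\sigma)\ne0$ is divisible by an ideal in the set
\[
\mathcal D=\{\fd:\ \N\fd\in\mathcal I,\ \omega(\fd)\le\tfrac34\log\log X\}.
\]
We sum \eqref{count} over $\mathcal D$.

The usual bound for non-negative multiplicative functions \cite[Theorem 01]{hallten} gives $\sum_{\N\fd\le Y}(3/4)^{\omega(\fd)}\ll Y(\log Y)^{-1/4}$. Since $\frac34\log\frac43-\frac14<-\frac1{30}$, it follows that for $Y\ge X^{1/4}$,
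\begin{equation}
\label{few}
\#\{\fd:\ \N\fd\le Y,\ \omega(\fd)\le\tfrac34\log\log X\}\ll Y(\log X)^{-1/30}.
\end{equation}

\textbf{Main terms.} Write $\fd=\fd_1\fd_2$ with $\fd_1$ simple, $\fd_2$ full, and coprime norms. By Lemma \ref{density}, the ideals with $\N\fd_2>X^{1/2}$ contribute $O(X^{-\eta/2}\log X)$ to $\sum_{\mathcal D}\rho(\fd)$. For any other $\fd_2$, the norm of $\fd_1$ lies in $\mathcal I/\N\fd_2$, and \eqref{few} gives $\sum1/\N\fd_1\ll T^2(\log X)^{-1/30}$. Since $\sum\rho(\fd_2)$ converges,
\[
X\sum_{\fd\in\mathcal D}\rho(\fd)\ll XT^2(\log X)^{-1/30}=X(\log X)^{-1/75}.
\]

\textbf{Error terms.} Put $U=BT^{-1/m}$. An ideal with $\lambda(\fd)>U$ has error $O(T)$ in \eqref{count}. By \eqref{few}, such ideals contribute $O(X(\log X)^{-1/75})$ in total. For the ideals with $\lambda(\fd)\le U$, apply Lemma \ref{short} to the $O(\log T)$ ranges that cover $\mathcal I$. Their contribution is
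\[
\ll B^{m-1}U(\log X)^\varepsilon=X(\log X)^{-1/(100m)+\varepsilon}.
\]
This proves \eqref{support}. Proposition \ref{asymptotic} and Theorem \ref{norms} follow. Q.E.D.

\section{Proof of finiteness of $V(k)/R$}
\label{proofsection}
Let $k$ be a number field. By Section \ref{nonminimal}, we may assume that $V$ is minimal and $V(k)\ne\emptyset$, so it remains to prove Theorem \ref{precise}. By Lemma \ref{nodes}, $Z=\operatorname{Spec}A$ for a field $A$ of degree $6$ over $k$.

Take two general points in one $R$-equivalence class. By Theorem \ref{maninthm} and \eqref{mult}, their composition lies on no line and has $\delta\equiv1$. Apply Proposition \ref{quartic}(ii) to this point, and fix the resulting $\theta$, $\Sigma^\circ$ and $y$.

\begin{proposition}
\label{represent}
Let $c\in k^*$ satisfy $(d,c)_v=1$ at every place $v$ with $Z(k_v)=\emptyset$. Then $\N_{A/k}(\sigma)\equiv c$ for some $\sigma\in\Sigma^\circ(k)$.
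\end{proposition}

\subsection{Proof of Proposition \ref{represent}}
Let $S_c$ be the finite set of places with $(d,c)_v=-1$. For $v\in S_c$, the field $A$ embeds in $k_v$ over $k$, and $K$ does not. If $K\subset A$, then $S_c$ is empty. In that case $c$ is a norm from $K$ by Hasse's theorem, and so is every $\N_{A/k}(\sigma)$. We may therefore assume that $d$ is not a square in $A$.

For $v\in S_c$, the polynomial $\N_{A/k}(t-\theta)$ has a simple root in $k_v$, so it takes all sufficiently small values on $k_v$. Choose $t_v\in k_v$ such that $(d,\N_{A/k}(t_v-\theta))_v=-1$. Let $\mathcal T$ be a finite set of places of $\Q$ that contains $\infty$, the primes ramified in $A(\sqrt d)$, and the places below $S_c$. By weak approximation, choose $\sigma_0\in\Sigma$ close to $t_v-\theta$ at $v\in S_c$ and close to $1$ at the other places above $\mathcal T$. Recall the projection formula
\begin{equation}
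\label{projection}
(d,\N_{A/k}\sigma)_v=\prod_{w\mid v}(d,\sigma)_w .
\end{equation}
It gives $\prod_{w\mid\mathcal T}(d,\sigma_0)_w=\prod_v(d,c)_v=1$.

The $\Q$-space $\Sigma$ has half the dimension of $A$, and it contains $k$ and $\theta$. So Theorem \ref{norms} applies. It gives an element $\sigma$, which we may take in $\Sigma^\circ(k)$ by Zariski density. By \eqref{projection}, $(d,\N_{A/k}\sigma)_v=(d,c)_v$ for every place $v$. Hasse's norm theorem gives $\N_{A/k}(\sigma)\equiv c$. Q.E.D.

\subsection{Places of good reduction}
We prove Theorem \ref{precise}(i). At a place that splits in $K$, every element is a norm. Let $v$ be a finite place that is inert in $K$. If a primitive integral Hermitian matrix of rank $2$ has a reduction of rank $2$, then \eqref{delta} is a unit for a suitable integral $a$. So it is a local norm.

The locus of rank $1$ is empty in $\PP(L)$, and in $\PP(L^\perp)$ it is supported on the finite \'etale scheme $Z$. Both facts persist modulo almost all $v$. For such $v$ we get $\delta\equiv1$ on $V(k_v)$. By Hasse's theorem, $\delta$ therefore takes finitely many values on $V(k)$.

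For such $v$, a point $x\in W_2(k_v)$ with $\delta(x)\not\equiv1$ reduces to a rational point of the reduction of $Z$. Then $Z(k_v)\neq\emptyset$ by Hensel's lemma. Hence $S$ is finite.

\subsection{Case 1: points off the lines with $\delta\equiv1$}
Choose $c_1,\dots,c_r\in\delta(W_2(k))$ that realize all the vectors $\big((d,\delta(x))_v\big)_{v\in S}$ with $x\in W_2(k)$. We can take $r\le2^{\#S}$. Let $Y_i$ be the open subset of $U_1\times U_{c_i}\times\Sigma^\circ\subset\mathbb A^{11}_k$ on which the expression
\[
\varphi_i(p_1,p_2,\sigma)=\pi\Big(\psi_1(p_1)\circ\big(\psi_{c_i}(p_2)\circ y(\sigma)\big)\Big)
\]
makes sense. This means that both pairs are transversal and that the resulting point lies in $W^\circ$.

Let $\bm P\in V(k)$ lie on no line, and let $\delta(\bm P)\equiv1$. By Proposition \ref{quartic}(i), $\bm P=\pi(x)$ with $x\in W^\circ(k)$. Choose $i$ such that $\delta(x)c_i$ is a local norm at all $v\in S$. By the definition of $S$, it is then a local norm at every $v$ with $Z(k_v)=\emptyset$. Propositions \ref{represent} and \ref{quartic}(ii) give $\sigma\in\Sigma^\circ(k)$ with
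\[
\delta(y(\sigma))\equiv\delta(x)c_i .
\]

The map $x_1\mapsto x_2=(x\circ x_1)\circ y(\sigma)$ is birational on $W$, and the set $\psi_1(U_1(k))$ is Zariski dense. So we can choose $x_1=\psi_1(p_1)$ such that both pairs are transversal and $x_2\in\Omega_{c_i}$. By \eqref{mult}, $\delta(x_2)\equiv c_i$. By Proposition \ref{rational}, $x_2=\psi_{c_i}(p_2)$ for some $p_2\in U_{c_i}(k)$. Now $x=x_1\circ(x_2\circ y(\sigma))$, and therefore
\[
\bm P=\varphi_i(p_1,p_2,\sigma)\in\varphi_i(Y_i(k)).
\]

Any two points of $Y_i(k)$ lie on a line in $\mathbb A^{11}_k$, and the restriction of $\varphi_i$ to this line extends to $\PP^1$. So $\varphi_i(Y_i(k))$ lies in a single $R$-equivalence class. By Theorem \ref{maninthm}, every class contains a point off the lines. Hence at most $r$ classes have $\delta\equiv1$.

\subsection{Case 2: arbitrary points}
For each of the finitely many values $a$ of $\delta$ on $V(k)$, choose a class $X_a$ with this value. The map $X\mapsto X\circ X_a$ is injective on $V(k)/R$. By \eqref{mult}, it sends classes with $\delta\equiv a$ to classes with $\delta\equiv1$. This proves Theorem \ref{precise}(ii).

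For $\bm Q\in X_a$, let $V_{\bm Q}\subset V$ be the open set of points $\bm P$ such that the pair $\bm P,\bm Q$ is transversal and $\bm P\circ\bm Q$ lies on no line. Since $X_a$ is Zariski dense, these open sets cover $V$. Choose a finite subcover. If $\bm P\in V_{\bm Q}(k)$ and $\delta(\bm P)\equiv a$, then Case 1 applies to $\bm P\circ\bm Q$. So $\bm P=\bm Q\circ\varphi_i(p)$ for some $i$ and some $p\in Y_i(k)$.

The finitely many maps $p\mapsto\bm Q\circ\varphi_i(p)$, each taken on the open subset of $Y_i$ where the pair is transversal, therefore cover $V(k)$. This proves Theorem \ref{precise}(iii), and with it Theorem \ref{main}. Q.E.D.

\subsection{Remark}
Over any field of characteristic zero, the same argument can be run without the point $y(\sigma)$, using one map $\pi(\psi_1(p_1)\circ\psi_c(p_2))$ for each value $c$ of $\delta$ on $W_2(k)$. For $V$ and $K$ as in Section \ref{defs}, it gives
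\[
\#\big(V(k)/R\big)\le[k^*:\N_{K/k}K^*]^2 .
\]
So $V(k)/R$ has at most four elements over any $p$-adic field, whatever the reduction of $V$. It has one element over a field of cohomological dimension $1$.

\section{Conjecture on cubic surfaces with a double-six}
\label{conjecture}
Theorem \ref{precise} bounds the difference between $R$-equivalence and Brauer equivalence in terms of the places in $S$. We expect that there is no difference.
\begin{conj}
On a smooth cubic surface with a stable double-six over a number field, two rational points are $R$-equivalent if and only if they are Brauer equivalent.
\end{conj}
To prove this by our method, one would need rational curves on $W$ along which $\delta$ changes at those places of $S$ where no Brauer class prevents it. The chords of a single quartic need not be enough for this.

For a cubic surface whose Galois group on the $27$ lines is the full Weyl group $W(E_6)$, there is no Hermitian determinantal equation. We do not know a substitute for the threefold $W$ in that case, and finiteness of $V(k)/R$ remains open there.

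\end{document}
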